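\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_\mathrm{m}}
\newcommand{\Ga}{\mathbf{G}_\mathrm{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ASp}{\mathrm{ASp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
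\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\rmH}{\mathrm{H}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Classifying spaces of spin groups in characteristic two]{Classifying spaces of spin groups in characteristic two and the Noether problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that over every field of characteristic $2$, the classifying space of the split group $\Spin_n$ is stably rational for every $n$. The same holds for the spin group of any non-degenerate quadratic form with trivial Clifford invariant. For $n\ge 15$, we show that the homogeneous space $\SL_N/\Spin_n$ is even rational, whatever the embedding. This is the range in which Merkurjev conjectured that retract rationality fails, so the statement of his conjecture is false in characteristic $2$. The proof realises a versal torsor as a family of integrable connections of rank one.
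\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field, let $G$ be an affine $k$-group scheme of finite type, and let $W$ be a generically free linear representation of $G$. The stable birational class of $W/G$ does not depend on $W$. It is called the classifying space of $G$ and is denoted by $BG$. The basic question about it is the following.\\

\noindent\textbf{Noether problem.} Is $BG$ stably rational over $k$? In other words, is $W/G\times\A^r$ rational for some $r\ge 0$?\\

A positive answer implies that $G$-torsors over infinite extensions of $k$ can be described by independent parameters; see \cite{CTS} for a survey. The answer can be negative for finite groups, even over the complex numbers \cite{Saltman}, and for non-split simply connected groups \cite{Merkurjev02}. Among the split simply connected groups of classical type, $\SL_n$ and $\Sp_{2n}$ have no non-trivial torsors over fields, and the answer is positive for them. This leaves the spin groups. Building on work of Bogomolov \cite{Bogomolov}, Kordonski\u{\i} \cite{Kordonskii} and Merkurjev \cite{Merkurjev17}, among others, Reichstein and Scavia \cite{RS} proved that $B\Spin_n$ is stably rational for $n\le 14$ over any field of characteristic different from $2$. Beyond this bound, the opposite behaviour has been predicted:

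\begin{conj}[Merkurjev \cite{Merkurjev17}]\label{conjecture}
If $n\ge 15$, then $B\Spin_n$ is not retract rational.
\end{conj}

The arguments for $n\le 14$ exploit the large generic stabilisers of the spin and half-spin representations, which are not available for $n\ge 15$. From that point on the essential dimension of $\Spin_n$ grows exponentially. This was discovered by Brosnan, Reichstein and Vistoli \cite{BRV}, and Totaro \cite{Totaro} showed that for $n\ge 15$ it takes the same values in characteristic $2$ as in characteristic $0$.

The Noether problem also has a sharper form, in which no variables may be added.\\

\noindent\textbf{Rationality problem for homogeneous spaces.} Given an embedding $G\hookrightarrow\SL_N$, is the variety $\SL_N/G$ rational?\\

Over an algebraically closed field, this is known when $G$ is connected and solvable and, in characteristic $0$, when $G$ is connected and the quotient has dimension at most $10$; see Chin and Zhang \cite{ChinZhang}.

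Here we solve the first problem for all split spin groups in characteristic $2$, and the second one in the whole range of Conjecture \ref{conjecture}. We know of no earlier solution of either problem for large $n$, in any characteristic. Our method is specific to characteristic $2$, and we do not decide Conjecture \ref{conjecture} in the other characteristics, where it is usually considered.

\subsection{Main results}
In characteristic $2$, commutators and anticommutators coincide. A Clifford algebra is then a quotient of a Weyl algebra, and a Clifford module is a module with an integrable connection. In rank one, integrability is a \emph{linear} condition. We use this to construct a versal spin torsor over a rational base, and obtain:

\begin{thm}[Theorem \ref{spin}]
Let $k$ be a field of characteristic $2$ and let $q$ be a non-degenerate quadratic form over $k$, of dimension $n\ge 3$, with trivial Clifford invariant. Then $B\Spin(q)$ is stably rational over $k$. In particular, $B\Spin_n$ is stably rational over $k$ for every $n\ge 3$.
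\end{thm}

There is no condition on the Arf invariant of $q$, so the quasi-split spin groups of quadratic forms are covered as well. It follows that in characteristic $2$ the Noether problem has a positive answer for every split simply connected group of classical type. The proof bounds the number of auxiliary variables, and the bound is small enough to remove them altogether:

\begin{thm}[Theorem \ref{rational}]
Let $k$ and $q$ be as above, with $n\ge 15$. For every embedding $\Spin(q)\hookrightarrow\SL_N$, the variety $\SL_N/\Spin(q)$ is rational over $k$.
\end{thm}

As a consequence, spin torsors satisfy weak approximation over an arbitrary field of characteristic $2$ (Corollary \ref{approximation}). We also solve the Noether problem for the Frobenius kernels of $\Spin_n$ (Proposition \ref{frobenius}).

The underlying construction works in every characteristic $p>0$. Weyl algebras were recently used in the opposite direction by Erol and Valloni \cite{EV}, who showed that for $p\ge 5$ the Noether problem has a negative answer for a central extension of $\alpha_p^3$ by $\mu_p^3$. In \cite[Remark 4.7]{EV} they ask what happens for central extensions of $\alpha_p^n$ by other powers of $\mu_p$. We answer this for the first power:

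\begin{prop}[Proposition \ref{heisenberg}]
Let $k$ be an algebraically closed field of characteristic $p>2$. If $G$ is a central extension of $\alpha_p^n$ by $\mu_p$, then $BG$ is stably rational.
\end{prop}

\subsection{Notation and conventions}
A \emph{variety} is a geometrically integral separated scheme of finite type over a field. A \emph{$k$-group} is an affine group scheme of finite type over $k$, possibly non-smooth, and an \emph{embedding} of $k$-groups is a closed immersion. The letter $R$ denotes a commutative $k$-algebra. Torsors and quotients are taken in the fppf topology. A smooth connected $k$-group is \emph{special} if its torsors over all field extensions of $k$ are trivial. Vector groups and $\Sp_{2m}$ are special, and an extension of special groups is special.

A representation $W$ of $G$ is \emph{generically free} if some dense $G$-stable open subset $U\subset W$ is a $G$-torsor over a variety. We write $W/G$ for this variety, which is well defined up to birational equivalence. If $T$ is an affine $k$-scheme with an action of $G$ and $P$ is a $G$-torsor over a field $K\supset k$, the twist of $T$ by $P$ is the $K$-scheme ${}^PT:=(P\times T)/G$.

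The polar form of a quadratic form $q$ is $b_q(v,w)=q(v+w)-q(v)-q(w)$. In characteristic $2$, we call $q$ \emph{non-degenerate} if the radical of $b_q$ is either zero, or a line on which $q$ is non-zero. We write $C(q)=C_0(q)\oplus C_1(q)$ for the Clifford algebra. The \emph{Clifford invariant} of $q$ is the Brauer class of $C(q)$ if $\dim q$ is even, and that of $C_0(q)$ if $\dim q$ is odd. Finally, $[a,b]$ is the binary form $aX^2+XY+bY^2$ when $a$ and $b$ are scalars; for operators, the brackets denote the commutator.

\section{Preliminaries}

\subsection{Twists and stable rationality}
We use the following form of the no-name method of Bogomolov and Katsylo \cite{BK}.

\begin{prop}\label{noname}
Let $G$ be a $k$-group acting on an affine $k$-variety $T$. Assume that:
\begin{enumerate}
\item[(a)] some dense $G$-stable open subset $T^\circ\subset T$ is a $G$-torsor over a rational variety;
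\item[(b)] for every field $K\supset k$ and every $G$-torsor $P$ over $K$, the twist ${}^PT$ is a rational $K$-variety.
\end{enumerate}
Then $W/G\times\A^{\dim T}$ is rational for every generically free representation $W$ of $G$.
\end{prop}
\begin{proof}
Let $U\subset W$ be a dense open subset which is a $G$-torsor over a variety. By descent, $(W\times T^\circ)/G$ is a vector bundle over $T^\circ/G$. Its dense open subset $X:=(U\times T^\circ)/G$ is therefore rational, by (a). The generic fibre of the projection $X\to U/G$ is a non-empty open subset of ${}^PT$, where $P$ is the generic fibre of $U\to U/G$. By (b), the variety $X$ is birational to $U/G\times\A^{\dim T}$.
\end{proof}

\subsection{Weyl algebras in positive characteristic}
Assume that $k$ has characteristic $p>0$, and fix $m\ge 1$. A \emph{Weyl system} on an $R$-module is a family of endomorphisms $x_1,\dots,x_m,y_1,\dots,y_m$ such that
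\begin{equation}\label{weyl}
[x_i,x_j]=[y_i,y_j]=0,\qquad [y_i,x_j]=\delta_{ij}.
\end{equation}
For $a,b\in R^m$, let $A_{a,b}$ be the $R$-algebra with generators $x_i,y_i$, subject to \eqref{weyl} and to the relations $x_i^p=b_i$ and $y_i^p=a_i$. The first assertion below is due to Revoy; we recall the argument.

\begin{lem}[\cite{Revoy}]\label{azumaya}
The algebra $A_{a,b}$ is an Azumaya $R$-algebra of rank $p^{2m}$. If $M$ and $M'$ are $A_{a,b}$-modules which are free of rank $p^m$ over $R$, then $A_{a,b}\to\End_R(M)$ is an isomorphism, and $M$ and $M'$ are isomorphic as $A_{a,b}$-modules, Zariski-locally on $R$.
\end{lem}
\begin{proof}
For the first assertion we may adjoin $p$-th roots of the $a_i$ and $b_i$ to $R$. After translating the generators by scalars, we may then assume that $a=b=0$. The algebra is a tensor product of $m$ factors, so we may also assume that $m=1$. Now $A_{0,0}$ is spanned by the $p^2$ monomials $x^iy^j$ with $0\le i,j<p$, and it acts on $R[x]/(x^p)$, with $y$ acting by differentiation. Since $y^j$ kills $1,\dots,x^{j-1}$ and sends $x^j$ to the unit $j!$, these monomials map to a basis of $\End_R(R[x]/(x^p))$. Hence $A_{0,0}$ is a matrix algebra.

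A homomorphism between Azumaya algebras of the same rank is an isomorphism, so $A_{a,b}=\End_R(M)$. By Morita equivalence, $M'\simeq M\otimes_R\Hom_{A_{a,b}}(M,M')$, and the second factor is an invertible $R$-module. It is trivial Zariski-locally.
\end{proof}

\subsection{Clifford groups}
Let $q$ be a non-degenerate quadratic form on a $k$-vector space $Q$. The even Clifford group of $q$ is the $k$-group defined by
\[\Gamma^+(q)(R)=\{g\in C_0(q)_R^\times \mid gQ_Rg^{-1}=Q_R\}.\]
The spin group is the kernel of the spinor norm, and there is an exact sequence
\begin{equation}\label{spinornorm}
1\longrightarrow\Spin(q)\longrightarrow\Gamma^+(q)\longrightarrow\Gm\longrightarrow 1.
\end{equation}
We shall also use that over any ring, two quadratic forms of the same even rank whose polar forms are perfect become isometric fppf-locally. All of this holds in every characteristic; see \cite[Chapter IV]{Knus} or \cite[Appendix C]{Conrad}.

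\section{General criterion for being stably rational}

\subsection{The setting}\label{setting}
In this section $k$ has characteristic $p>0$. We fix a $k$-vector space $S$ of dimension $p^m$ and a Weyl system $x_1,\dots,x_m,y_1,\dots,y_m$ on $S$ whose members have scalar $p$-th powers. Let $V\subset\End(S)$ be its linear span. The commutator is a symplectic form on $V$, and
\[L:=k\cdot 1\oplus V\]
is a Lie subalgebra of $\End(S)$. By Lemma \ref{azumaya}, it generates $\End(S)$ as an algebra. For $\ell\in L_R$, the operator $\ad(\ell)^2$ kills $L_R$, hence so does $\ad(\ell^p)=\ad(\ell)^p$. Thus $\ell^p$ is a scalar.

The Lie algebra automorphisms of $L$ which fix $1$ form the group
\[\ASp(V):=V^\vee\rtimes\Sp(V),\]
in which $\lambda\in V^\vee$ acts by the translation $w\mapsto w+\lambda(w)$ for $w\in V$. Given a closed subgroup $H\subset\ASp(V)$, define a closed subgroup $\Gamma_H\subset\GL(S)$ by
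\[\Gamma_H(R):=\{g\in\GL(S_R)\mid gL_Rg^{-1}=L_R\text{ and }\Ad(g)|_{L_R}\in H(R)\}.\]
It acts on the affine scheme
\[T_H:=H\times S\qquad\text{by}\qquad g\cdot(h,v):=(\Ad(g)\circ h,\,gv).\]
For $h\in H(R)$, the operators $h(x_i),h(y_i)$ form a Weyl system on $S_R$.

\begin{defn}
The subgroup $H\subset\ASp(V)$ is \emph{large} if for every $R$ and all $a,b\in R^m$ there exists, fppf-locally on $R$, an element $h\in H(R)$ such that $h(x_i)^p=b_i$ and $h(y_i)^p=a_i$ for all $i$.
\end{defn}

Since $(w+\lambda)^p=w^p+\lambda^p$ for a scalar $\lambda$, every subgroup containing $V^\vee$ is large.

We now describe what will be the quotient of $T_H$ by $\Gamma_H$. For $b\in R^m$, put
\[E_b:=R[t_1,\dots,t_m]/(t_1^p-b_1,\dots,t_m^p-b_m).\]
This algebra is free over $R$ on the monomials $t^e$ with $0\le e_i<p$, and the partial derivatives $\partial_i$ are well defined on it. An element killed by all the $\partial_i$ lies in $R$. Let $Y$ be the functor
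\[Y(R):=\{(b,z)\mid b\in R^m,\ z\in (E_b)^m,\ \partial_iz_j=\partial_jz_i\text{ for all }i,j\}.\]
In the monomial basis the matrices of the $\partial_i$ do not depend on $b$. The conditions on $z$ are therefore linear equations with constant coefficients, and \emph{$Y$ is an affine space over $k$}.

Let $(h,v)\in T_H(R)$. Put $b_i:=h(x_i)^p$ and consider the $R$-linear map
\[\phi_{h,v}\colon E_b\longrightarrow S_R,\qquad f\longmapsto f(h(x_1),\dots,h(x_m))\,v.\]
Let $T_H^\circ\subset T_H$ be the open subscheme on which $\phi_{h,v}$ is bijective. On it, define $z_i\in E_b$ by $\phi_{h,v}(z_i)=h(y_i)v$. The relations \eqref{weyl} give $[h(y_i),f(h(x))]=(\partial_if)(h(x))$, so that
\begin{equation}\label{connection}
\phi_{h,v}^{-1}\,h(x_i)\,\phi_{h,v}=t_i,\qquad \phi_{h,v}^{-1}\,h(y_i)\,\phi_{h,v}=\partial_i+z_i.
\end{equation}
The operators $h(y_i)$ commute and $[\partial_i+z_i,\partial_j+z_j]=\partial_iz_j-\partial_jz_i$. We thus obtain a morphism
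\[\pi\colon T_H^\circ\longrightarrow Y,\qquad (h,v)\longmapsto(b,z).\]
For $g\in\Gamma_H(R)$ we have $\phi_{g\cdot(h,v)}=g\circ\phi_{h,v}$. Hence $T_H^\circ$ is $\Gamma_H$-stable and $\pi$ is invariant.

\subsection{The general statement}

\begin{thm}\label{torsor}
If $H$ is large, then $\pi\colon T_H^\circ\to Y$ is a $\Gamma_H$-torsor.
\end{thm}

\begin{rmk}
The scalars $a_i$ in the proof below are the components of the $p$-curvature of the connection $d+\sum z_i\,dt_i$; see \cite[\S5]{Katz}. The use of closed differential forms to describe the relations between algebras of exponent $p$ goes back to Hochschild \cite{Hochschild}, and for quadratic forms to Kato \cite{Kato}. The point here is to keep the connection itself, and not only its $p$-curvature, since this is what produces a torsor.
\end{rmk}

\begin{proof}
We first show that $\Gamma_H(R)$ acts simply transitively on the non-empty fibres of $T_H^\circ(R)\to Y(R)$. Let $(h,v)$ and $(h',v')$ have the same image. An element $g$ carrying the first to the second satisfies $\phi_{h',v'}=g\circ\phi_{h,v}$, so the only candidate is $g:=\phi_{h',v'}\circ\phi_{h,v}^{-1}$. It sends $v$ to $v'$, and \eqref{connection} shows that $g\,h(\ell)\,g^{-1}=h'(\ell)$ for all $\ell\in L_R$. Hence $\Ad(g)$ preserves $L_R$ and induces $h'h^{-1}\in H(R)$ on it. So $g$ lies in $\Gamma_H(R)$ and carries $(h,v)$ to $(h',v')$.

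It remains to lift a given point $(b,z)\in Y(R)$, fppf-locally. The operators $t_i$ and $D_i:=\partial_i+z_i$ form a Weyl system on $E_b$. The operator $D_i^p$ commutes with every $t_j$, so it is the multiplication by some $a_i\in E_b$. It also commutes with every $D_j$, so $\partial_ja_i=0$ for all $j$, and $a_i\in R$. This makes $E_b$ a module over $A_{a,b}$.

As $H$ is large, we may assume that there is an $h\in H(R)$ with $h(x_i)^p=b_i$ and $h(y_i)^p=a_i$. This makes $S_R$ a second module over $A_{a,b}$. By Lemma \ref{azumaya}, we may further assume that there is an isomorphism of $A_{a,b}$-modules $\phi\colon E_b\to S_R$. Put $v:=\phi(1)$. Then $\phi_{h,v}=\phi$ and $h(y_i)v=\phi(D_i(1))=\phi(z_i)$. Thus $(h,v)$ lies in $T_H^\circ(R)$ and maps to $(b,z)$.
\end{proof}

\begin{cor}\label{criterion}
Assume that $H$ is large, special, and rational as a variety. Let $G\subset\Gamma_H$ be a closed subgroup such that $T_H^\circ$ is a $G$-torsor over a rational variety. Then
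\[W/G\times\A^{p^m+\dim H}\]
is rational for every generically free representation $W$ of $G$. This applies in particular to $G=\Gamma_H$.
\end{cor}
\begin{proof}
We check condition (b) of Proposition \ref{noname} for $T=T_H$. Let $P$ be a $G$-torsor over a field $K$. Then ${}^PT_H={}^PH\times{}^PS$. The second factor is a $K$-vector space. The group $G$ acts on $H$ by left translations, through the homomorphism $\Ad\colon G\to H$, so the first factor is an $H$-torsor over $K$. It is trivial since $H$ is special, and it is therefore rational. The last assertion follows from Theorem \ref{torsor}.
\end{proof}

\section{Stable rationality for spin groups}

In this section $k$ has characteristic $2$, and $q$ is a non-degenerate quadratic form with trivial Clifford invariant on a $k$-vector space $Q$ of dimension $n\ge 3$. We put $m:=\lfloor n/2\rfloor$ and
\[\tau(n):=\begin{cases}2^m+2m^2+3m&\text{if }n=2m+1,\\ 2^m+2m^2+m&\text{if }n=2m.\end{cases}\]

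\subsection{General identifications}
Assume first that $n$ is odd, and fix an isomorphism $C_0(q)\simeq\End(S)$, where $\dim S=2^m$. Let $\epsilon$ span the radical of $b_q$. As $\epsilon w+w\epsilon=0$ for $w\in Q$ and $\epsilon^2=q(\epsilon)\neq0$, the element $\epsilon$ is central and invertible in $C(q)$. For $v,w\in Q$ we have
\[[\epsilon v,\epsilon w]=q(\epsilon)\,b_q(v,w),\qquad (\epsilon v)^2=q(\epsilon)\,q(v).\]
Choose a complement of $k\epsilon$ in $Q$ and a basis of it which is symplectic for $q(\epsilon)b_q$. Multiplying this basis by $\epsilon$ gives a Weyl system on $S$ with scalar squares. We are thus in the setting of \S\ref{setting}, with $L=\epsilon Q$.

\begin{prop}\label{odd}
Let $n$ be odd and let $H=\ASp(V)$. Then $\Gamma^+(q)=\Gamma_H$, and $T_H^\circ$ is a $\Gamma^+(q)$-torsor over the affine space $Y$.
\end{prop}
\begin{proof}
Since $\epsilon$ is central and invertible, an element of $C_0(q)_R^\times=\GL(S_R)$ normalises $Q_R$ if and only if it normalises $L_R$. It then induces a Lie algebra automorphism of $L_R$ fixing $1$. This proves the first claim. The second is Theorem \ref{torsor}, as $H$ contains $V^\vee$.
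\end{proof}

Assume now that $n$ is even, and fix an isomorphism $C(q)\simeq\End(S)$, where again $\dim S=2^m$. A symplectic basis of $(Q,b_q)$ is a Weyl system on $S$ with scalar squares, so we are in the setting of \S\ref{setting} with $V=Q$. We regard the scalars $a_i=(\partial_i+z_i)^2$ from the proof of Theorem \ref{torsor} as regular functions on $Y$. Put $\delta:=\sum_iq(x_i)q(y_i)\in k$; its class is the Arf invariant of $q$. Let $Y'\subset Y\times\A^1$ be the closed subscheme defined by
\begin{equation}\label{arf}
c^2+c=\delta+\sum_{i=1}^m a_ib_i,
\end{equation}
where $c$ is the coordinate on $\A^1$.

\begin{prop}\label{even}
Let $n$ be even and let $H=\Sp(V)$. Then $H$ is large, $\Gamma^+(q)$ is a closed subgroup of $\Gamma_H$, and $T_H^\circ$ is a $\Gamma^+(q)$-torsor over $Y'$.
\end{prop}
\begin{proof}
Let $a,b\in R^m$. The form $[b_1,a_1]\perp\dots\perp[b_m,a_m]$ has a perfect polar form, so it is fppf-locally isometric to $q_R$. An isometry sends the standard basis to a symplectic basis of $V_R$ whose members have squares $b_i$ and $a_i$. Hence $H$ is large. By definition, $\Gamma_H$ is the normaliser of $V$ in $C(q)^\times$, so $\Gamma^+(q)(R)=\Gamma_H(R)\cap C_0(q)_R$.

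For $h\in H(R)$, put $\theta(h):=\sum_ih(x_i)h(y_i)\in C_0(q)_R$. The relations \eqref{weyl} give
\begin{equation}\label{theta}
[\theta(h),w]=w\quad\text{for all }w\in V_R,\qquad \theta(h)^2+\theta(h)=\sum_ih(x_i)^2\,h(y_i)^2.
\end{equation}
By the first formula, the derivation $\ad(\theta(h))$ is zero on $C_0(q)_R$ and is the identity on $C_1(q)_R$. So the centraliser of $\theta(h)$ is $C_0(q)_R$, and $c(h):=\theta(h)+\theta(1)$ is central, hence a scalar. By the second formula and \eqref{connection}, we obtain a morphism
\[\pi'\colon T_H^\circ\longrightarrow Y',\qquad (h,v)\longmapsto(\pi(h,v),c(h)).\]

For $g\in\Gamma_H(R)$ we have $\theta(\Ad(g)\circ h)=g\,\theta(h)\,g^{-1}$. Therefore $c(\Ad(g)\circ h)=c(h)$ if and only if $g$ commutes with $\theta(h)$, that is, if and only if $g\in\Gamma^+(q)(R)$. Together with Theorem \ref{torsor}, this shows that $\pi'$ is $\Gamma^+(q)$-invariant and that $\Gamma^+(q)(R)$ acts simply transitively on its non-empty fibres.

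Finally, let $(b,z,c)\in Y'(R)$. By Theorem \ref{torsor}, we may assume that $(b,z)=\pi(h,v)$ for some $(h,v)$. Both $c$ and $c(h)$ solve \eqref{arf}, so their sum is an idempotent. After decomposing $R$ as a product, we may assume that $c(h)=c$ or $c(h)=c+1$. In the second case, pick $w\in V$ with $q(w)\neq0$. Then $w\in\Gamma_H(k)$, and $w\,\theta(h)\,w^{-1}=\theta(h)+1$ by \eqref{theta}. So $w\cdot(h,v)$ lifts $(b,z,c)$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{spin}
For every generically free representation $W$ of $\Spin(q)$, the variety $W/\Spin(q)\times\A^{\tau(n)}$ is rational over $k$. In particular, $B\Spin(q)$ is stably rational.
\end{thm}

\begin{rmk}
In characteristic different from $2$, one can still identify the spinor module with the Clifford algebra of an $m$-dimensional subspace and write the remaining generators in terms of elements $z_i$. That algebra is not commutative, however, and the integrability condition acquires terms which are quadratic in the $z_i$. This is where our argument stops.
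\end{rmk}

\begin{proof}[Proof of Theorem \ref{spin}]
Let $H=\ASp(V)$ if $n$ is odd and $H=\Sp(V)$ if $n$ is even. This group is large, special and rational, and $2^m+\dim H=\tau(n)$. By Propositions \ref{odd} and \ref{even}, the variety $T_H^\circ$ is a $\Gamma^+(q)$-torsor over $Y$, respectively over $Y'$. By \eqref{spinornorm}, it is a $\Spin(q)$-torsor over the total space of a $\Gm$-torsor on $Y$, respectively on $Y'$. A $\Gm$-torsor is Zariski-locally trivial and $Y$ is an affine space. In view of Corollary \ref{criterion}, it only remains to prove that $Y'$ is rational.

We use the coordinates $b_i,s_i,u_I$ on $Y$ given by Lemma \ref{coordinates} below. Multiplying \eqref{curvature} by $b_i$ and summing over $i$, we find
\[\sum_ia_ib_i=\sum_{|I|\text{ odd}}u_I^2\,b_I+\Big(\sum_is_ib_i\Big)^2+\sum_is_ib_i.\]
After the change of variable $c':=c+\sum_is_ib_i$, equation \eqref{arf} becomes
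\[c'^2+c'+\delta=\sum_{|I|\text{ odd}}u_I^2\,b_I.\]
The right-hand side has the form $b_1F+F'$, where the polynomials $F$ and $F'$ do not involve $b_1$. Moreover $F\neq0$, since it contains the monomial $u_{\{1\}}^2$. Solving for $b_1$ identifies the open subscheme $\{F\neq0\}$ of $Y'$ with a dense open subset of an affine space. The scheme $Y'$ is geometrically integral, because it is covered faithfully flatly by the variety $T_H^\circ$. Hence $Y'$ is rational.
\end{proof}

Here are the coordinates that were needed. For a subset $I$ of $\{1,\dots,m\}$, write $t_I:=\prod_{i\in I}t_i$ and $b_I:=\prod_{i\in I}b_i$.

\begin{lem}\label{coordinates}
Let $p=2$ and $b\in R^m$. The tuples $z$ such that $(b,z)\in Y(R)$ are exactly those of the form
\[z_i=s_it_i+\sum_{I\ni i}u_I\,t_{I\setminus\{i\}}\qquad(1\le i\le m),\]
for uniquely determined scalars $s_1,\dots,s_m$ and $u_I$, where $I$ runs over the non-empty subsets of $\{1,\dots,m\}$. In these coordinates,
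\begin{equation}\label{curvature}
a_i=s_i^2b_i+s_i+\sum_{I\ni i}u_I^2\,b_{I\setminus\{i\}}.
\end{equation}
\end{lem}
\begin{proof}
The displayed tuples satisfy $\partial_iz_j=\partial_jz_i$, and they determine the $s_i$ and $u_I$. Conversely, let $(b,z)\in Y(R)$. As $\partial_i^2=0$, we have $\partial_j\partial_iz_i=\partial_i^2z_j=0$ for all $j$, so $s_i:=\partial_iz_i$ is a scalar. After subtracting $s_it_i$ from $z_i$ for each $i$, we may assume that $z_i$ does not involve $t_i$. Write $z_i=\sum_{I\ni i}u_{i,I}\,t_{I\setminus\{i\}}$. The equation $\partial_iz_j=\partial_jz_i$ then says that $u_{i,I}=u_{j,I}$ whenever $i,j\in I$. This proves the first claim. For the second, note that $a_i=(\partial_i+z_i)^2=z_i^2+\partial_i(z_i)$ and that squaring is additive in $E_b$.
\end{proof}

\begin{cor}\label{approximation}
Let $K\supset k$ be any field, and let $K_1,\dots,K_r$ be its completions at finitely many pairwise inequivalent non-trivial absolute values. Then the restriction map
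\[\rmH^1(K,\Spin(q))\longrightarrow\prod_{i=1}^r\rmH^1(K_i,\Spin(q))\]
is surjective.
\end{cor}
\begin{proof}
Embed $\Spin(q)$ in some $\GL_N$ and let $X:=\GL_N/\Spin(q)$. This variety is smooth, and it is stably rational by Theorem \ref{spin} applied to the space of $N\times N$ matrices. By weak approximation on affine space and the implicit function theorem, $X(K)$ is dense in $\prod_iX(K_i)$. For each $i$, the set $\rmH^1(K_i,\Spin(q))$ is the set of orbits of $\GL_N(K_i)$ on $X(K_i)$. These orbits are open because $\Spin(q)$ is smooth, and the claim follows.
\end{proof}

\section{Rationality of the homogeneous spaces}

We keep the assumptions of the previous section, and put $d:=\dim\Spin(q)=n(n-1)/2$.

\begin{thm}\label{rational}
Let $\Spin(q)\hookrightarrow\SL_N$ be an embedding. If $N(N-d-1)>\tau(n)$, then $\SL_N/\Spin(q)$ is rational over $k$. If $n\ge15$, this inequality holds for every embedding.
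\end{thm}

\subsection{A reduction step}
The idea is that most of the columns of a matrix can serve as the auxiliary variables of Theorem \ref{spin}.

\begin{lem}\label{columns}
Let $W$ be a $k$-vector space of dimension $N$, and let $G\subset\SL(W)$ be a smooth closed subgroup of dimension $d\le N-2$. Then the representation $W^{d+1}$ is generically free, and $\SL(W)/G$ is birational to
\[W^{d+1}/G\times\A^{N(N-d-1)-1}.\]
\end{lem}
\begin{proof}
Over an algebraic closure of $k$, the fixed space in $W^{d+1}$ of an element $g\neq1$ of $G$ has codimension at least $d+1$. Since $\dim G=d$, the union of these subspaces is not dense. The same count applies to the kernels of the non-zero elements of $\mathrm{Lie}(G)\subset\End(W)$, as $\dim\mathrm{Lie}(G)=d$. So there is a dense $G$-stable open subset of $W^{d+1}$ on which each stabiliser has a single geometric point and zero Lie algebra, and is therefore trivial. By Gabriel's theorem, a variety with a free action of $G$ contains a dense $G$-stable open subset $U$ which is a torsor over a variety; see \cite[Theorem 4.7]{BF}. This proves the first claim.

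Put $r:=N-d-1\ge1$. Identify $\SL(W)$ with the hypersurface $\{\det=1\}$ in $W^N=W^{d+1}\times W^r$, with $G$ acting on the left; by inversion, the quotient is isomorphic to $\SL(W)/G$. The projection to $W^{d+1}$ is equivariant and dominant. Let $P$ be the generic fibre of $U\to U/G$. The determinant is $G$-invariant, so it descends to a non-zero multilinear form on $({}^PW)^r$. The generic fibre of $\SL(W)/G\dashrightarrow U/G$ is the hypersurface on which this form equals $1$. Its equation has degree one in some coordinate, so it is rational, of dimension $Nr-1$.
\end{proof}

\subsection{Proof of Theorem \ref{rational}}
The first assertion follows from Lemma \ref{columns} and Theorem \ref{spin}.

For the second, extend scalars to an algebraic closure and use the standard coordinates on the weight lattice of type $B_m$ or $D_m$. The weights of a faithful representation generate this lattice, so one of them has all its coordinates in $\frac12+\Z$. The Weyl group contains all sign changes in type $B_m$ and all even sign changes in type $D_m$. Counting the resulting weights gives
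\[N\ge2^{\lfloor(n-1)/2\rfloor}\ge2^{m-1}.\]
Now let $n\ge15$. The inequality $2^{\lfloor(n-1)/2\rfloor}\ge d+8$ holds for $n=15$ and $n=16$. Replacing $n$ by $n+2$ doubles its left-hand side and less than doubles its right-hand side, so it holds for all $n\ge15$. Hence $N-d-1\ge7$. On the other hand $m\ge7$, so that $2m^2+3m\le2^m$ and $\tau(n)\le2^{m+1}\le4N$. Therefore $N(N-d-1)\ge7N>\tau(n)$.\qed

\section{Examples}

\subsection{An explicit family of quadratic forms}
Let $K$ be an infinite field of characteristic $2$. Our torsor gives the following normal form: a non-degenerate quadratic form $q$ of dimension $2m$ over $K$ has trivial Clifford invariant if and only if
\[q\simeq\mathop{\perp}_{i=1}^{m}\Big[\,b_i,\ s_i^2b_i+s_i+\sum_{I\ni i}u_I^2\,b_{I\setminus\{i\}}\Big]\]
for some $b_i,s_i,u_I\in K$. Indeed, by Lemma \ref{coordinates} the Clifford algebra of the right-hand side acts on the space $E_b$ of dimension $2^m$, so it is split. Conversely, if $C(q)$ is split, then $T_{\Sp(V)}^\circ$ is a dense open subset of a rational $K$-variety, so it has a $K$-point $(h,v)$. In the basis $h(x_i),h(y_i)$ the form $q$ has the stated shape, with parameters the coordinates of $\pi(h,v)$. The number of parameters is $2^m+2m-1$. Some exponential growth is unavoidable in a versal spin torsor, by \cite{Totaro}.

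\subsection{Frobenius kernels of spin groups}

\begin{prop}\label{frobenius}
Let $k$ be a field of characteristic $2$, let $n\ge3$ and $r\ge1$, and let $G_r$ be the $r$-th Frobenius kernel of the split group $G=\Spin_n$. Then $BG_r$ is stably rational.
\end{prop}
\begin{proof}
Embed $G$ in some $\GL_N$. Let $K$ be the function field of $\GL_N/G$ and let $P$ be the generic torsor. The generic fibre of $\GL_N/G_r\to\GL_N/G$ is $P/G_r$. This is the $r$-th Frobenius twist of $P$, and it is a torsor under the split, hence rational, group $G/G_r$. By Theorem \ref{spin} it suffices to show that it has a $K$-point. For this it is enough that $P$ become trivial over $K':=K^{1/2}$.

Let $q$ be the quadratic form attached to $P$. Suppose that $n$ is odd, so that the radical is spanned by a vector $\epsilon$ with $q(\epsilon)=1$. Over $K'$, each member $w$ of a symplectic basis of a complement can be replaced by the isotropic vector $w+q(w)^{1/2}\epsilon$. So $q_{K'}$ is split. If $n$ is even, write $q\simeq\mathop{\perp}_i\beta_i[1,\gamma_i]$ with $\beta_i\in K^\times$. Over $K'$ the $\beta_i$ are squares, so $q_{K'}$ is Witt equivalent to $[1,\sum_i\gamma_i]$, which is hyperbolic since $q$ has trivial Arf invariant.

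In both cases the $\SO_n$-torsor induced by $P_{K'}$ is trivial. Hence $P_{K'}$ comes from a class in $\rmH^1(K',\mu_2)$. The spinor norm $\SO_n(K')\to\rmH^1(K',\mu_2)$ of the split form is surjective, so $P_{K'}$ is trivial.
\end{proof}

\subsection{Infinitesimal Heisenberg groups}

\begin{prop}\label{heisenberg}
Let $k$ be an algebraically closed field of characteristic $p>2$, and let $G$ be a central extension of $\alpha_p^n$ by $\mu_p$. Then $BG$ is stably rational.
\end{prop}
\begin{proof}
Let $G'$ be the pushout of $G$ along $\mu_p\subset\Gm$. As $G'/G\simeq\Gm$, the map $\GL_N/G\to\GL_N/G'$ attached to an embedding of $G'$ is a $\Gm$-torsor. So it suffices to treat $G'$.

A commutative extension of a finite commutative $k$-group by $\Gm$ is split \cite[\S23]{Mumford}. Hence a central extension of $\alpha_p^n$ by $\Gm$ is determined by its commutator pairing. Since $\alpha_p$ is self-dual with endomorphism ring $k$, this pairing is given by a skew-symmetric matrix over $k$.

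For $m\ge1$, take $S=k[x_1,\dots,x_m]/(x_1^p,\dots,x_m^p)$ and $y_i=\partial/\partial x_i$ in \S\ref{setting}, and put $\Theta_m:=\Gamma_{V^\vee}$. Put also $\Theta_0:=\Gm$. By Lemma \ref{azumaya}, a translation $\lambda\in V^\vee(R)$ extends to an automorphism of $\End(S_R)$ if and only if its coordinates have zero $p$-th powers, and such an automorphism is locally inner. So $\Theta_m$ is a central extension of $\alpha_p^{2m}$ by $\Gm$. Its Lie algebra is $\{\xi\in\End(S)\mid[\xi,L]\subset k\}=L$, whose centre is a line. It therefore has no direct factor $\alpha_p$, and its commutator pairing is non-degenerate.

The classification of skew-symmetric matrices now gives $G'\simeq\Theta_m\times\alpha_p^{n-2m}$ for some $m$. The space $B\Theta_m$ is stably rational, by Corollary \ref{criterion} with $H=V^\vee$ if $m\ge1$, and trivially if $m=0$. So is $B\alpha_p$, by Proposition \ref{noname} with $T=\Ga$. The classifying space of a product is the product of the classifying spaces, and the proposition follows.
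\end{proof}

\end{document}
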